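\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mf}{\mathfrak}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bD}{\mathbf D}
\newcommand{\bW}{\mathbf W}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
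\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\RG}{\mathrm R\Gamma}

\begin{document}

\title[Smooth representations as coherent sheaves]{Smooth representations of inner forms as coherent sheaves on the stack of Langlands parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 11S37, 20C08, 14F08}
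\maketitle

\begin{abstract}
Let $F$ be a non-archimedean local field. For every reductive $F$-group and every Bernstein component of enhanced Langlands parameters, we prove that the derived endomorphism algebra of the associated coherent Springer sheaf is an explicit twisted affine Hecke algebra.

For all inner forms of $\GL_n$ and $\SL_n$ we deduce that the whole derived category of smooth representations embeds fully faithfully in ind-coherent sheaves on the stack of Langlands parameters, compatibly with parabolic induction. The same holds for symplectic, special orthogonal and unitary groups over $p$-adic fields. There is no condition on depth, genericity or residual characteristic.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $X$ be an algebraic stack and let $\cS$ be a coherent complex on $X$ without self-extensions in nonzero degrees. Then the derived category of $\End(\cS)$-modules is a full subcategory of $\IndCoh(X)$, so the noncommutative algebra $\End(\cS)$ is a piece of the geometry of $X$. The categorical local Langlands conjecture \cite{BCHN1,FaSc,Hel,Zhu1} predicts that every Bernstein block of a reductive group $G$ over a non-archimedean local field $F$ arises in this way, with $X$ the stack $\Par_G$ of Langlands parameters.

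For inner forms of $\GL_n$ and $\SL_n$, Aubert, Baum, Plymen and Solleveld \cite{ABPS1} described the irreducible representations in a block as a twisted extended quotient, which can also be built from Langlands parameters. Their stratified equivalences do not preserve module categories. Later Aubert, Moussaoui and Solleveld \cite{AMS2} attached a Hecke algebra to each Bernstein component of enhanced parameters. For inner forms of $\SL_n$ they found that it need not be Morita equivalent to the corresponding block. We compute the algebra which the stack $\Par_G$ itself provides, and we show that it does describe these blocks.

Let $\fs^\vee$ be an inertial class of cuspidal enhanced parameters of a Levi subgroup $L$. It comes with a torus $T$ of unramified twists and a cuspidal complex on $\Par_L$. Spectral parabolic induction along a parabolic subgroup $P$ turns that complex into the \emph{coherent Springer sheaf} $\cS_P$ on $\Par_G$. Our first result is

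\begin{thmintro}\label{thm:1}
Let $G$ be any connected reductive $F$-group, and let $\fs^\vee$ and $P$ be as above.
\begin{itemize}
\item[(1)] $\RHom(\cS_P,\cS_P)$ is concentrated in degree zero. The sheaves attached to different inertial classes are orthogonal.
\item[(2)] There is an isomorphism $\End(\cS_P)\cong\cH(\fs^\vee)$ which is the identity on $\cO(T)$. Here $\cH(\fs^\vee)$ is the twisted affine Hecke algebra of Definition \ref{def:H}.
\end{itemize}
\end{thmintro}

\noindent Some comments on $\cH(\fs^\vee)$ are in order.

\noindent$\bullet$ It is an order in a twisted crossed product $\C(T)\rtimes\C[\Gamma,\natural]$. The order is cut out by residue conditions along certain divisors of $T$, which we call mirrors, and by vanishing conditions along translates of the mirrors. All these data are read off from the Langlands parameter.

\noindent$\bullet$ At $q=1$ the conditions degenerate to those for $\cO(T)\rtimes\C[\Gamma,\natural]$, the algebra of the twisted extended quotient $(T/\!/\Gamma)_\natural$.

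\noindent$\bullet$ The finite group $\Gamma$ may contain translations, and $\natural$ may be nontrivial on these. So $\cH(\fs^\vee)$ can record a Brauer class on the Bernstein torus, which the algebras of \cite{AMS2} do not.

\medskip
\noindent\emph{Outline of the proof.}
\begin{itemize}
\item Step 1: Near a semisimple parameter we pass from Hodge modules on the Vogan variety to coherent sheaves on $\Par_G$, by taking associated graded objects. This identifies completions of $\End(\cS_P)$, up to Morita equivalence, with completions of graded Hecke algebras.
\item Step 2: We compute $\End(\cS_P)$ over the function field of $T$, where the 2-cocycle is visible.
\item Step 3: We show that an order of this kind is determined by its generic fibre and its behaviour along divisors (see the Appendix).
\end{itemize}

Step 3 applies on the $p$-adic side too. Let $\fs=[L,\sigma]_G$ be an inertial class with $\sigma$ unitary, and let $\Pi_P=I_P^G(\sigma\otimes\cO(T))$ be Bernstein's progenerator. Over $\C(T)$ its endomorphism algebra becomes a crossed product $\cA(\sigma)$ of $\C(T)$ by a finite group $\Gamma(\sigma)$.

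\begin{thmintro}\label{thm:2}
There is a continuous fully faithful functor $\bD(G)^\fs\to\IndCoh(\Par_G)$ which sends $\Pi_P$ to $\cS_P$ for every $P$, compatibly with the actions of $\cO(T)$, if and only if:
\begin{itemize}
\item[(i)] $\Gamma(\sigma)=\Gamma$ as groups of automorphisms of $T$;
\item[(ii)] the zeros of Harish-Chandra's $\mu$-function on $T$ are the mirrors, and its poles are their translates;
\item[(iii)] $\cA(\sigma)$ and $\C(T)\rtimes\C[\Gamma,\natural]$ have the same class in the Brauer group of $\C(T)^\Gamma$.
\end{itemize}
\end{thmintro}

These conditions involve no sheaves, and we verify them in the following cases.

\begin{thmintro}\label{thm:3}
Let $G$ be one of the following groups:
\begin{itemize}
\item an inner form of $\GL_n(F)$ or of $\SL_n(F)$;
\item a symplectic, special orthogonal or unitary group, not necessarily quasi-split, with $F$ of characteristic zero.
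\end{itemize}
For every standard Levi subgroup $M$, including $G$, there is a continuous fully faithful functor
\[
\mathrm{LL}_M\colon\bD(M)\longrightarrow\IndCoh(\Par_M),
\]
such that $\mathrm{LL}_G\circ I_Q^G\cong\Eis_Q\circ\,\mathrm{LL}_M$ for the standard parabolic subgroup $Q$ with Levi factor $M$. An irreducible representation is sent to a coherent complex supported over the semisimple parameter of its cuspidal support.
\end{thmintro}

For inner forms of $\SL_n$, parameters are taken modulo $\SL_n(\C)$, as in \cite{ABPS1}. For classical groups we use \cite{AMS3}, and hence the endoscopic results on which that paper rests.

Let us compare this with earlier work. Embeddings as in Theorem \ref{thm:3} are known for $\GL_n(F)$ and for Iwahori blocks of split groups \cite{BCHN1}, and in depth zero \cite{Zhu2}. Helm, Solleveld and Xu \cite{HSX} constructed them for the \emph{generic} blocks of many quasi-split groups. Hansen and Mann \cite{HaMa} obtain the Fargues--Scholze equivalence for $\GL_n$ and many classical groups, conditionally on a compatibility with Eisenstein series. Theorem \ref{thm:3} is unconditional in this respect, and it includes the non-generic blocks and the non-quasi-split groups in every depth. Our functors depend on choices, and we do not compare them with the construction of \cite{FaSc}. Nor do we treat the Whittaker normalization, which concerns the generic blocks and is part of \cite{HSX}.

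The closest work is that of Bertoloni Meli and Koshikawa \cite{BMK}. They classify cuspidal coherent sheaves, introduce generalized coherent Springer sheaves, and use them to decompose $\IndCoh(\Par_G)$ semiorthogonally. In their setting they prove part (1) of Theorem \ref{thm:1}, and for pure inner forms they compare these sheaves with constructible ones. Their main theorems do not determine the endomorphism algebra. Sections \ref{sec:local} and \ref{sec:Hodge} thus overlap substantially with \cite{BMK}. We give independent proofs in the form that we need, and the Hodge filtration makes the construction of cuspidal sheaves uniform. The weight conditions in these sections come from \cite{SpVdB,PaTo}, and the passage through filtered $\cD$-modules from \cite{BCHN2,Che}. The description of Hecke algebras by residues is due to Ginzburg, Kapranov and Vasserot \cite{GKV}. The reduction to rank one is in the spirit of \cite{Hei,Sol1}.

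\section{Preliminaries}\label{sec:prelim}

All functors are derived. We write $\Coh$ for the bounded derived category of coherent sheaves, and $\bD(G)$ for the derived category of smooth complex $G$-representations. Let $q$ be the order of the residue field of $F$, and let $\Fr$ be an element of the Weil group $\bW_F$ with norm $|\Fr|=q$.

Let $\check G$ be the complex dual group. To accommodate inner forms we fix an isogeny $\tilde G\to\check G$ of connected groups, possibly the identity. Preimages of subgroups are also indicated by a tilde. The stack $\Par_G$ classifies pairs $(\varphi,N)$ modulo $\tilde G$. Here $\varphi\colon\bW_F\to{}^LG$ is a smooth L-homomorphism, not necessarily semisimple, and $N\in\Lie\check G$ satisfies $\Ad\varphi(w)N=|w|N$.

The restriction of $\varphi$ to inertia is locally constant up to conjugation. Fix it, let $H$ be its centralizer in $\tilde G$, and let $H'$ be the variety of possible values of $\varphi(\Fr)$. The corresponding open and closed substack of $\Par_G$ is the derived zero locus
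\begin{equation}\label{eq:piece}
\{(g,N)\in H'\times\mf h:\Ad(g)N=qN\}/H .
\end{equation}
The closed points of $\Spec R$, where $R=\cO(H')^H$, are semisimple parameters. For a parabolic subgroup $P$ with Levi factor $L$ one defines $\Par_P$ in the same way. From the maps $\Par_L\xleftarrow{r}\Par_P\xrightarrow{p}\Par_G$ we get $\Eis_P=p_*r^*$, which preserves $\Coh$.

Put $T=(Z(\check L)^{\bW_F})^\circ$ and $\mf t=\Lie T$. Let $\psi\colon\bW_F\times\SL_2(\C)\to{}^LL$ be a bounded discrete parameter. Let $N$ and $h$ be the images of the standard nilpotent and semisimple elements of $\mf{sl}_2$, and write
\[
J_L=Z_{\tilde L}(\psi(\bW_F)),\qquad S=Z_{\tilde L}(\psi).
\]
An irreducible representation $\rho$ of $\pi_0(S)$ is \emph{cuspidal} \cite{AMS1} if its restriction to $\pi_0(Z_{J_L^\circ}(N))$ is a sum of cuspidal representations in Lusztig's sense. We fix such a $\rho$. For $t\in T$ let $\psi_t$ be the unramified twist of $\psi$ which multiplies $\psi(\Fr)$ by $t$, and put $\varphi_t(w)=\psi_t(w)|w|^{h/2}$. The inertial class $\fs^\vee$ is the class of $(L,\psi,\rho)$ up to such twists and $\tilde G$-conjugation.

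Consider the group
\[
\tilde\Gamma=\{g\in\tilde G: g\text{ normalizes }T\text{ and }g\psi g^{-1}=\psi_c\text{ for some }c\in T\}.
\]
It acts on $T$ by $\psi_{g\cdot t}=g\psi_tg^{-1}$, with kernel $S$. The quotient $\tilde\Gamma/S$ is a finite group of affine automorphisms which preserves the compact subtorus. Let $\Gamma\subset\tilde\Gamma/S$ be the stabilizer of $\rho$. By Mackey theory
\[
\C[\Gamma,\natural]:=\End_{\tilde\Gamma}\big(\Ind_S^{\tilde\Gamma}\rho\big)
\]
is a twisted group algebra, with a basis $\{[\gamma]:\gamma\in\Gamma\}$. We put
\[
\cA=\C(T)\rtimes\C[\Gamma,\natural],\qquad f\,[\gamma]=[\gamma]\,(f\circ\gamma).
\]

For $u$ in the compact subtorus of $T$ let $J_u=Z_{\tilde G}(\psi_u(\bW_F))$. The nonzero weights of $T$ in $\Lie J_u$ form a root system, possibly not reduced, whose Weyl group lies in the stabilizer $\Gamma_u$; see \cite[\S2]{Lus1} and \cite[\S1]{AMS2}.

Let $\alpha$ be a primitive character of $T$, and let $\Delta=\{\alpha=a\}$ with $|a|=1$. The sum $\mf j_\Delta$ of the weight spaces in $\Lie J_u$ with weights in $\Z_{>0}\alpha$ is the same for all compact $u\in\Delta$. We call $\Delta$ a \emph{mirror} if $\mf j_\Delta\ne0$. Then a reflection $s_\Delta\in\Gamma$ fixes $\Delta$ pointwise. Let $n\alpha$ be the smallest weight in $\mf j_\Delta$, and let $c_\Delta-1$ be the size of the largest Jordan block of $\ad N$ on $\mf j_\Delta$. Thus $c_\Delta$ is Lusztig's parameter \cite[2.10]{Lus1}. The \emph{translates} of $\Delta$ are the two divisors
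\[
\Delta^\pm=\{\alpha=a\,q^{\pm c_\Delta/2n}\}.
\]
Parabolic subgroups with Levi factor $L$ correspond to chambers in $X_*(T)\otimes\mathbb R$. We put $\Delta^P=\Delta^+$ if $\alpha$ is positive on the chamber of $P$, and $\Delta^P=\Delta^-$ otherwise. We say that $\Delta$ \emph{separates} $P$ and $Q$ if $\Delta^P\neq\Delta^Q$.

\begin{defn}\label{def:H}
Choose involutions $\tilde s_\Delta\in\C^\times[s_\Delta]$ such that $[\gamma]\tilde s_\Delta[\gamma]^{-1}=\tilde s_{\gamma\Delta}$. Let $\cH_{Q,P}$ be the set of all $\sum_\gamma[\gamma]f_\gamma\in\cA$ with the following properties.
\begin{itemize}
\item The $f_\gamma$ have at most simple poles along the mirrors, and no other poles.
\item If $z$ is an equation of a mirror $\Delta$, then $\sum_\gamma[\gamma]\otimes(zf_\gamma)|_\Delta$ lies in $\C[\Gamma,\natural](1-\tilde s_\Delta)\otimes\C(\Delta)$.
\item $f_\gamma$ vanishes on $\Delta^P$ whenever $\Delta$ separates $P$ and $\gamma^{-1}Q$.
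\end{itemize}
We put $\cH(\fs^\vee)=\cH_{P,P}$.
\end{defn}

It will follow from Theorem \ref{thm:order} and Section \ref{sec:Hecke} that such involutions exist, that $\cH(\fs^\vee)$ is an algebra, and that its isomorphism class does not depend on the involutions. For the Iwahori block of a split group this is the residue description of the affine Hecke algebra, compare \cite{GKV}.

\section{Local models}\label{sec:local}

Let $J$ be a complex reductive group, possibly disconnected, and let $y\in\mf j$ be a real cocharacter. Write $\mf j_n$ for the $n$-eigenspace of $\ad y$, and put $K=Z_J(y)$ and $V=\mf j_1$. The group $K$ has finitely many orbits in $V$. Define
\[
X=X(J,y)=\Spec\Lambda/K,\qquad\Lambda=\cO(\mf k\times V)\otimes\textstyle\bigwedge V^*,
\]
where $\Lambda$ is the Koszul complex of the map $(x,v)\mapsto[x,v]$.

For a cocharacter $\la$ of $K$ we indicate fixed parts by a superscript $\la$, and sums of weight spaces by superscripts like $\la\ge0$ or $\la<0$. Let $P_\la\subset K$ be the subgroup associated with $\la$. The Koszul complex $\Lambda^{\la\ge0}$ on $\mf k^{\la\geq0}\times V^{\la\ge0}$ gives a diagram
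\begin{equation}\label{eq:corr}
X^\la=X(J^\la,y)\xleftarrow{\ r\ }\Spec\Lambda^{\la\ge0}/P_\la\xrightarrow{\ p\ }X ,
\end{equation}
and we put $\Eis_\la=p_*r^*$.

Every semisimple parameter is of the form $\varphi(w)=\varphi_b(w)|w|^y$, with $\varphi_b$ bounded and $y$ a real cocharacter of $J=Z_{\tilde G}(\varphi_b(\bW_F))$. Let $\hat R$ be the completion of $R$ at $\varphi$. We refer to the flat base change to $\hat R$ as \emph{completion at $\varphi$}.

\begin{lem}\label{lem:slice}
The ring $\hat R$ is the completion of $\cO(\mf k)^K$ at $0$, and $\Par_G\otimes\hat R\cong X(J,y)\otimes\hat R$. Let $P$ be defined by a cocharacter $\la$ of $T$. The completion of $\Eis_P\cF$ at $\varphi$ is the sum, over the classes of semisimple parameters $\varphi'$ of $L$ that are $\tilde G$-conjugate to $\varphi$, of $\Eis_\la$ applied to the completion of $\cF$ at $\varphi'$.
\end{lem}
\begin{proof}
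By the Cayley--Hamilton theorem, $\exp$ is a morphism of schemes on $\mf k\otimes\hat R$. By Luna's slice theorem, $x\mapsto\exp(x)\varphi(\Fr)$ identifies $(\mf k\otimes\hat R)/K$ with $(H'\otimes\hat R)/H$. The operator $\Ad(\exp(x)\varphi(\Fr))-q$ is invertible on the eigenspaces of $\varphi(\Fr)$ in $\mf h$ other than $V$. On $V$ it is $\ad x$ times an invertible operator. This proves the first claim.

The diagram \eqref{eq:corr} and the diagram defining $\Eis_P$ are both unions of components of the diagram of graded and filtered points \cite[\S1]{HaLe}. Its formation commutes with base change in $\Spec R$. The components which occur correspond to the $K$-classes of cocharacters of $K$ that are $\tilde G$-conjugate to $\la$, that is, to the $\varphi'$.
\end{proof}

The group $\C^\times$ acts on $X$ by scaling $\mf k$ and the exterior generators. In this section and the next, all coherent complexes on $X$ are graded for this action, but $\RHom$ is formed after forgetting the grading. Let $y'$ be the component of $y$ in the derived algebra of $\mf j_\Z=\bigoplus_{n\in\Z}\mf j_n$. It is a central rational cocharacter of $K$ which contracts $V$. Hence the \emph{underlying complex} of $\cF\in\Coh(X)$ over $\cO(\mf k\times V)$ has a finite minimal free resolution. It is generated by the cohomology of $\cF|_0=\cF\otimes_{\cO(\mf k\times V)}\C$.

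\begin{defn}
Put $\eta(\la)=-\langle\la,\det V^{\la<0}\rangle$. We call $\cF\in\Coh(X)$ \emph{basic} if, for every $\la$, all $\la$-weights of $H^*(\cF|_0)$ are at most $\eta(\la)$. We call it \emph{cuspidal} if in addition they are less than $\eta(\la)$ whenever $\la$ is not central in $J$.
\end{defn}

\begin{lem}\label{lem:CT}
Let $\cF$ be basic. There is a basic complex $\CT_\la\cF\in\Coh(X^\la)$ such that $\RHom(\Eis_\la\cG,\cF)=\RHom(\cG,\CT_\la\cF)$ for all $\cG$ of $\la$-weight zero. Its underlying complex is the part of $\la$-weight zero of
\begin{equation}\label{eq:CT}
\cF|_{\mf k^\la\times V^\la}\otimes\det V^{\la<0}[-\dim V^{\la<0}].
\end{equation}
The complex $\cF$ is cuspidal if and only if $\CT_\la\cF=0$ for all noncentral $\la$. If $J^\la$ is minimal subject to $\CT_\la\cF\ne0$, then $\CT_\la\cF$ is cuspidal.
\end{lem}
\begin{proof}
The right adjoint of $\Eis_\la$ is $r_*p^!$. We have
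\[
p^!\cF=\RHom_\Lambda(\Lambda^{\la\geq0},\cF)\otimes\det(\mf k^{\la<0})^*[\dim\mf k^{\la<0}].
\]
By the Koszul--Tate resolution of $\Lambda^{\la\ge0}$, this is filtered with graded pieces
\[
\cF|_{\mf k^{\la\ge0}\times V^{\la\ge0}}\otimes\det V^{\la<0}[-\dim V^{\la<0}]\otimes\Sym^i(V^{\la<0}[-2]),\qquad i\ge0 .
\]
All weights here are $\le0$, and the part of weight zero is as stated. The functor $r_*$ takes cohomology of the unipotent radical of $P_\la$, which does not change that part. We let $\CT_\la\cF$ be the weight zero part of $r_*p^!\cF$.

Let $\mu$ commute with $\la$. For large $n$, the weights of $(\CT_\la\cF)|_0$ that reach or exceed the bound for $\mu$ correspond to the weights of $\cF|_0$ that reach or exceed the bound for $n\la+\mu$. As $J^{n\la+\mu}=J^\la\cap J^\mu$, the remaining claims follow.
\end{proof}

Every $v\in V$ lies in an $\mf{sl}_2$-triple in $\mf j_\Z$ whose semisimple element $h_v$ is in $\mf k$. Let $V^\circ$ be the set of $v$ with $h_v=2y'$. For such $v$ we have $[\mf k,v]=V$, so $V^\circ$ is either empty or the open orbit. Let $X^\circ\subset X$ be the open substack over $V^\circ$.

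\begin{lem}\label{lem:open}
Let $\cF$ and $\cG$ be basic, and let one of them be cuspidal. Then $\RHom(\cF,\cG)=\RHom(\cF|_{X^\circ},\cG|_{X^\circ})$. In particular a cuspidal complex which vanishes over the generic point of $V$ is zero.
\end{lem}
\begin{proof}
Put $U=\mf k\times V\times V^*$. Koszul duality \cite{Hir} identifies $\Coh(X)$ with the matrix factorizations of $\langle\xi,[x,v]\rangle$ on $U/K$, compatibly with restriction to open subsets of $V$. By the minimal resolution, $\cF$ corresponds to a factorization on $\cO_U\otimes H^*(\cF|_0)$. So $\RHom(\cF,\cG)=\RG(U,\mathcal E)^K$, where $\mathcal E$ is a dg module with underlying module $\cO_U\otimes\Hom(H^*\cF|_0,H^*\cG|_0)$. Its cohomology is supported in the critical locus, on which $[x,v]=0$ and $[\xi,v]=0$.

We use stability with respect to the character $\chi=\prod_{n>0}\det(\mf j_n)^n$ of $K$. Consider a Kempf--Ness stratum of $U$, with destabilizing cocharacter $\la$. This $\la$ is not central in $J$, because $\langle\la,\chi\rangle\neq0$. The determinant of the normal bundle of the stratum has $\la$-weight
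\[
\langle\la,\det U^{\la<0}\rangle-\langle\la,\det\mf k^{\la<0}\rangle=-\eta(\la)-\eta(-\la).
\]
The weights of $\Hom(H^*\cF|_0,H^*\cG|_0)$ are less than $\eta(\la)+\eta(-\la)$. Hence the local cohomology of $\mathcal E$ along the stratum has no $K$-invariants, by the argument of \cite[\S2]{Tel}. So we may restrict $\mathcal E$ to the semistable locus.

It remains to show that a critical point $(x,v,\xi)$ is semistable if and only if $v\in V^\circ$. The function $\prod_{n>0}\det(\ad(v)^{2n}\colon\mf j_{-n}\to\mf j_n)^n$ is a semi-invariant of weight $\chi$ which does not vanish on $V^\circ$. For $v\notin V^\circ$, put $\la=h_v/2-y'\ne0$. It centralizes the triple of $v$. As $x$ and $\xi$ commute with $v$, they have nonnegative weights for $h_v$, and so also for $\la$. Finally $\langle\la,\chi\rangle$ is the trace of $\ad y'\ad\la$ on $\mf j_\Z$, which equals $-\mathrm{tr}(\ad\la)^2<0$. So the point is unstable.
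\end{proof}

The next lemma is a form of equivariant localization. Let $Y$ be a smooth variety with an action of $\C^\times$. For a component $Y_i$ of the fixed locus let $\cN_i^+$ and $\cN_i^-$ be the positive and negative parts of its normal bundle. For an equivariant perfect complex $\cG$ put
\[
\cG^\flat_i=\cG|_{Y_i}\otimes\det\cN_i^-[-\mathrm{rk}\,\cN_i^-].
\]

\begin{lem}\label{lem:BB}
Let $\pi\colon Y\to A$ be an equivariant projective morphism to a linear representation of $\C^\times$. Suppose that all $\cG_i^\flat$ have weights $\le m$. Then $(\pi_*\cG)^\flat$ has weights $\le m$. Its part of weight $m$ equals that of $\RG_{A^{\ge0}}(A,\pi_*\cG)$, and is filtered by the weight $m$ parts of the $\pi_*\cG_i^\flat$. This is compatible with the action of any group commuting with $\C^\times$.
\end{lem}
\begin{proof}
The set $Y^+=\pi^{-1}(A^{\ge0})$ is the union of the Bia\l ynicki-Birula cells of the $Y_i$. So $\RG_{A^{\ge0}}(A,\pi_*\cG)=\RG_{Y^+}(Y,\cG)$ is filtered by the local cohomology along these cells. The local cohomology along the cell of $Y_i$ is filtered by the complexes $\RG(Y_i,\cG_i^\flat\otimes\Sym^j(\cN_i^-\oplus(\cN_i^+)^*))$. Only $j=0$ contributes to the top weight. Apply the same filtration to $\pi_*\cG$ on $A$, and compare.
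\end{proof}

A \emph{cuspidal pair} for $(J,y)$ is a cuspidal pair $(N,\rho)$ for $J$ such that $N\in V$ and $y-h_N/2$ is central in $J$. We also require that $Z(J^\circ)^\circ$ is central in $J$, and we denote its Lie algebra by $\mf t$. Since $N$ is distinguished, $N\in V^\circ$ and $X^\circ=\mf t\times B S$ with $S=Z_K(N)$.

\begin{prop}\label{prop:Hom}
Let $(N,\rho)$ and $(N',\rho')$ be cuspidal pairs for $(J^\la,y)$ and $(J^\mu,y)$. Let $\cC$ and $\cC'$ be cuspidal complexes which restrict to $\cO(\mf t)\otimes\rho$ and $\cO(\mf t')\otimes\rho'$ over the open orbits. Then $\RHom(\Eis_\la\cC,\Eis_\mu\cC')$ is concentrated in degree zero and free over $\cO(\mf t)$. Its rank is the number of cosets $gK^\mu\subset K$ such that $g$ carries $J^\mu$ to $J^\la$ and the class of $(N',\rho')$ to that of $(N,\rho)$.
\end{prop}
\begin{proof}
First let $\la$ be arbitrary. The underlying complex of $\Eis_\mu\cC'$ is the direct image of a perfect complex $\cG$ on $Y=K\times^{P_\mu}(\mf k^{\mu\ge0}\times V^{\mu\ge0})$. On the fibre over the base point, $\cG$ is filtered by $\cC'\otimes\bigwedge^i(V^{\mu>0})^*$.

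The $K^\la$-orbits of components of $Y^\la$ correspond to the double cosets $K^\la gK^\mu$ such that $g\mu$ commutes with $\la$. Consider one with $g=1$. There $\cN^-$ has the weights of $\mf k^{\la<0}\oplus V^{\mu\ge0,\la<0}$. Since $\cC'$ is basic, $\cG^\flat$ has weights at most $m=\langle\la,\det\mf k^{\la<0}\rangle$. Since $\cC'$ is cuspidal, the weight $m$ occurs only if $\la$ is central in $J^\mu$. In that case the part of weight $m$ is the complex which defines $\Eis_\mu\cC'$ for the group $J^\la$, tensored with $\det\mf k^{\la<0}[-\dim\mf k^{\la<0}]$.

By Lemma \ref{lem:BB} and \eqref{eq:CT}, $\Eis_\mu\cC'$ is basic, and the underlying complex of $\CT_\la\Eis_\mu\cC'$ is filtered by those of
\begin{equation}\label{eq:Mackey}
\Eis_{g\mu}(g\cC')\in\Coh(X^\la),\qquad g\in K^\la\backslash\{g\in K:gJ^\mu g^{-1}\subset J^\la\}/K^\mu .
\end{equation}

Now take $\la$ as in the statement, and let $\cF\in\Coh(X^\la)$ be basic. By Lemma \ref{lem:open}, $\RHom(\cC,\cF)=\Hom_S(\rho,\cF_N)$. Here $\cF_N$ is the fibre at $N$ of the underlying complex, regarded as a perfect complex over $\cO(\mf t)$. Moreover $\RHom(\cF,\cC)$ is its $\cO(\mf t)$-dual. If $gJ^\mu g^{-1}\ne J^\la$, then $\RHom(\Eis_{g\mu}g\cC',\cC)=0$ by Lemma \ref{lem:CT}. So that term of \eqref{eq:Mackey} contributes nothing to $\RHom(\cC,\CT_\la\Eis_\mu\cC')$. Each remaining term contributes $\cO(\mf t)$ in degree zero if $g$ carries $(N',\rho')$ to the class of $(N,\rho)$, and nothing otherwise.
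\end{proof}

\section{Hodge modules and cuspidal sheaves}\label{sec:Hodge}

We use the following results of Saito \cite{Sai}. Direct images of polarizable Hodge modules under projective morphisms are strict. They satisfy the relative hard Lefschetz theorem, and the decomposition theorem in the filtered derived category. A local system with finite monodromy is a summand of a variation of Hodge structure of type $(0,0)$. So every simple $K$-equivariant $\cD_V$-module has a $K$-stable Hodge filtration, which we normalize to start in degree $0$.

For a smooth $K$-variety $Y$ put $\Lambda_Y=\cO(\mf k)\otimes\Omega_Y^\bullet$. Here $\Omega_Y^1$ has degree $-1$, and the differential is the contraction $\iota_x$. Then $\Spec\Lambda_Y/K$ is the shifted tangent stack of $Y/K$, and $\Lambda_V=\Lambda$. For an equivariant $\cD_Y$-module $M$ with a $K$-stable good filtration, define the dg $\Lambda_Y$-module
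\[
\Phi(M)=\big(\cO(\mf k)\otimes\Omega_Y^\bullet\otimes\gr M,\ \iota_x+\gr\nabla\big),
\]
with $\gr_pM$ in degree $2p$. The differential has square zero because $\mf k$ preserves the filtration. Setting $x=0$ gives $\gr\DR(M)$, up to a regrading.

Let $\Lambda^!=\cO(V\times V^*)\otimes\bigwedge\mf k$ be the Koszul complex of the moment map. For $Y=V$ the module $\gr M$ is a $\Lambda^!$-module, and $\Phi$ is the functor of linear Koszul duality \cite{MiRi}. It is an equivalence from graded coherent complexes on $\Spec\Lambda^!/K$ to graded coherent complexes on $X$, and
\begin{equation}\label{eq:Kos}
\Ext^i_X(\Phi M,\Phi M')=\bigoplus\nolimits_{a+2k=i}\Ext^a_{\Lambda^!,K}(\gr M,\gr M')_k .
\end{equation}

Let $(N,\rho)$ be a cuspidal pair for $(J,y)$. Let $C$ be the simple $\cD_V$-module which extends the local system $\mathcal L$ on $V^\circ$ given by $\rho$. It is clean \cite[\S4.4]{Lus3}.

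\begin{prop}\label{prop:cusp}
The complex $\Phi(C)$ is cuspidal, and $\Phi(C)|_{X^\circ}=\cO(\mf t)\otimes\rho$.
\end{prop}
\begin{proof}
The second claim is clear, as the filtration on $C|_{V^\circ}$ has a single jump. Normalize $V$ in the cover $K/S^\circ\to V^\circ$ and resolve the singularities equivariantly. This gives a projective morphism $\pi\colon Y\to V$ with $Y$ smooth, and $C$ is a filtered direct summand of $\pi_+\cO_Y$. Fix $\la$. By taking components of weight zero, we make the splitting $\la$-equivariant. Thus $\gr\DR(C)$ is a summand of $\bigoplus_p\pi_*\Omega_Y^p$, up to shifts. All $(\Omega_Y^p)^\flat_i$ have weights $\le0$, so $\Phi(C)$ is basic by Lemma \ref{lem:BB}.

Suppose that $\Phi(C)$ is not cuspidal. By Lemma \ref{lem:CT} there is a noncentral $\la$ such that $\CT_\la\Phi(C)$ is nonzero and cuspidal. By Lemma \ref{lem:open} it is nonzero over the function field $k$ of $V^\la$. For a $\la$-equivariant filtered complex $M$ of $\cD_V$-modules, let $\Psi(M)$ be the weight zero part of the filtered complex
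\[
k\otimes_{\cO(V^\la)}\RG_{V^{\la\ge0}}(V,\DR_{V/V^\la}M).
\]
The generic fibre $Y_k$ of $Y\to V^\la$ is smooth, and the components $Y_{k,i}$ of its fixed locus are smooth and projective. The complex $\Psi(\pi_+\cO_Y)$ is the weight zero part of $\RG_{Y_k^+}(Y_k,\Omega^\bullet_{Y_k/k})$.

By Lemma \ref{lem:BB}, the total dimension of $H^*(\gr\Psi(\pi_+\cO_Y))$ is at most the sum of the Hodge numbers of the $Y_{k,i}$. The total dimension of $H^*(\Psi(\pi_+\cO_Y))=H^*_{Y_k^+}(Y_k)$ is the sum of their Betti numbers, because the long exact sequences of the cells split by purity. So the spectral sequence of $\Psi(\pi_+\cO_Y)$ degenerates. The same then holds for its summand $\Psi(C)$.

By cleanness, $H^*(\Psi(C))$ has the dimension of $H_c^*((v+V^{\la>0})\cap V^\circ,\mathcal L^\vee)$ for general $v\in V^\la$. This variety is the fixed locus of the action $z^{-2}\Ad(z^{h_N})$ of $\C^\times$ on $(v+\mf j^{\la>0})\cap\Ad(J^\circ)N$. The latter variety has no compactly supported cohomology with coefficients in a cuspidal local system, by the definition of cuspidality. By the localization theorem, neither has the fixed locus. Hence $\Psi(C)$ is acyclic, and so is $\gr\Psi(C)$.

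Now $\gr\DR_V(C)$ is an iterated extension of the $\Omega^i_{V^\la}\otimes\gr\DR_{V/V^\la}(C)$. By \eqref{eq:CT} and Lemma \ref{lem:BB}, the restriction of $\CT_\la\Phi(C)$ to $x=0$ vanishes over $k$. By the graded Nakayama lemma $\CT_\la\Phi(C)$ vanishes over $k$, a contradiction.
\end{proof}

Next let $C$ come from a cuspidal pair for $(J^\mu,y)$. Its pullback to $V^{\mu\ge0}$ spreads out to a Hodge module $\tilde C$ on $Y=K\times^{P_\mu}V^{\mu\ge0}$. With $\pi\colon Y\to V$ the natural map, $\Ind_\mu C=\pi_+\tilde C$ is Lusztig's induced complex.

\begin{lem}\label{lem:ind}
$\Eis_\mu\Phi(C)$ is a direct sum of shifts of the $\Phi(M)$, where $M$ runs through the simple summands of $\Ind_\mu C$, with their multiplicities.
\end{lem}
\begin{proof}
Let $(Y_1,K_1)\to(Y_2,K_2)$ be smooth, with $K_1\to K_2$ surjective. Then $\Lambda_{Y_1}$ is flat over $\Lambda_{Y_2}$, so $\Phi$ commutes with pullback. Apply this to the $K^\mu$-torsor over $Y$, with the group $K\times K^\mu$, and its maps to $Y$ and to $V^\mu$. We get $r^*\Phi(C)=\Phi(\tilde C)$, and hence $\Eis_\mu\Phi(C)=\pi_*\Phi(\tilde C)$.

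Let $\mathcal E$ be the complex on $\Spec\Lambda^!/K$ which is Koszul dual to this. Choose coordinates $v_j$ on $V$, with dual coordinates $\xi_j$. As a complex over $\cO(V\times V^*)$, and up to shifts,
\[
\mathcal E=\pi_*\Big(\Omega_Y^\bullet\otimes\gr\tilde C\otimes\C[\xi],\ \gr\nabla+\sum\nolimits_j\xi_j\,\pi^*dv_j\Big).
\]
This is the associated graded of the Gauss--Manin complex which computes $\pi_+\tilde C$. By strictness, the cohomology modules of $\mathcal E$ are the $\gr H^i(\pi_+\tilde C)$.

The equivariant Chern class of a relatively ample line bundle lies in $H^0(Y,\Lambda_Y)^K$. It gives an endomorphism of $\mathcal E$ of degree two, which induces the associated graded of the Lefschetz operator. By the hard Lefschetz theorem and Deligne's criterion \cite{Del}, $\mathcal E$ is the sum of its shifted cohomology modules. Finally, $H^i(\pi_+\tilde C)$ is a sum of intermediate extensions of equivariant variations of Hodge structure with finite monodromy. So it is a sum of simple modules with shifted Hodge filtrations.
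\end{proof}

\begin{cor}\label{cor:Ext}
For finitely many $(\mu_i,C_i)$ as above there is an algebra isomorphism
\[
\End\Big(\bigoplus\nolimits_i\Eis_{\mu_i}\Phi(C_i)\Big)\cong\End^*_{D^b_K(V)}\Big(\bigoplus\nolimits_i\Ind_{\mu_i}C_i\Big).
\]
It respects the gradings, up to rescaling and shifting the summands.
\end{cor}
\begin{proof}
For each simple $M$ which occurs, choose $n_M$ such that $\Phi(M)[n_M]$ is a summand on the left. By Propositions \ref{prop:Hom} and \ref{prop:cusp}, $n_M$ is unique. Moreover the term $(a,k)$ of \eqref{eq:Kos} vanishes unless $a+2k=n_{M'}-n_M$.

The equivariant derived category of $\cD_V$-modules consists of the equivariant dg modules over the Koszul complex of the quantum moment map \cite{BeLu}. That complex is filtered, with associated graded $\Lambda^!$. So there is a multiplicative spectral sequence from $\Ext_{\Lambda^!,K}(\gr M,\gr M')$ to $\Ext_K(M,M')$. It degenerates by parity. The filtration on $\Ext^a_K(M,M')$ has a single jump, at $k=(n_{M'}-n_M-a)/2$, and these numbers add up under composition. Hence the Ext-algebra is isomorphic to its associated graded. Now use Lemma \ref{lem:ind}.
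\end{proof}

\section{Hecke algebras}\label{sec:Hecke}

We return to the data $(L,\psi,\rho)$. Write $t\in T$ as $u\,q^{y_0}$, with $u$ compact and $y_0$ real. The local model of $\Par_G$ at $\varphi_t$ is $X(J_u,y_0+h/2)$. That of $\Par_L$ is $X(J_L,h/2)$, for every $t$. On the latter we have the cuspidal complex $\Phi(C)$ attached to $(N,\rho)$.

As $\mf t$ acts trivially on $V$, we have $\Phi(C)=\cO(\mf t)\otimes\cC_0$, where $\cC_0=\Phi(C)\otimes_{\cO(\mf t)}\C$. By Lemma \ref{lem:open}, $\End\Phi(C)=\cO(\mf t)$. So $\cC_0$ is supported over the closed point $0$ of $\Spec\cO(\mf k)^K$. By Lemma \ref{lem:slice} it can be regarded as a coherent complex on $\Par_L$, supported over $\varphi_1$. Let $a\colon T\times\Par_L\to\Par_L$ be the action by unramified twists, and put
\[
\cC=a_*(\cO_T\boxtimes\cC_0),\qquad\cS_P=\Eis_P\cC .
\]
The map $t\mapsto\varphi_t$ from $T$ to the space of semisimple parameters is finite, so these complexes are coherent. The algebra $\cO(T)$ acts on them.

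Let $\cS_{P,t}$ be the completion of $\Eis_\la\Phi(C)$ on the local model at $\varphi_t$, where $\la$ lies in the chamber of $P$. By Lemma \ref{lem:slice}, the completion of $\cS_P$ at $\varphi_t$ is the sum of the $\cS_{P,t'}$ with $\varphi_{t'}$ conjugate to $\varphi_t$. On each summand $\cO(T)$ acts through its completion $\hat\cO_{t'}\cong\hat\cO(\mf t)$. Conjugation gives $\gamma$-semilinear isomorphisms
\begin{equation}\label{eq:conj}
\cS_{\gamma^{-1}Q,t}\cong\cS_{Q,\gamma t},\qquad\gamma\in\Gamma .
\end{equation}

\begin{lem}\label{lem:proj}
$\RHom(\cS_P,\cS_Q)$ is concentrated in degree zero. It is a projective right $\cO(T)$-module of rank $|\Gamma|$. The sheaves of different inertial classes are orthogonal.
\end{lem}
\begin{proof}
Each cohomology group is finitely generated over $R$, so we may check this after completion. By Proposition \ref{prop:Hom}, $\RHom(\cS_{P,t},\cS_{Q,t'})$ is free over $\hat\cO_t$ and lives in degree zero. Its rank is the number of $\gamma\in\Gamma$ with $\gamma t=t'$. For different inertial classes the corresponding number is zero.
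\end{proof}

\begin{lem}\label{lem:gen}
There are $\cO(T)$-bilinear isomorphisms $\Hom(\cS_P,\cS_Q)\otimes_{\cO(T)}\C(T)\cong\cA$, compatible with composition.
\end{lem}
\begin{proof}
Let $T_{\rm reg}$ be the set of $t$ such that, for all $t'$ with $\varphi_{t'}$ conjugate to $\varphi_t$, the torus $T$ acts trivially on the space $\mf k\times V$ of $\varphi_{t'}$. It is open, dense and $\tilde\Gamma$-stable. For $t\in T_{\rm reg}$ the local models of $G$, $P$ and $L$ have the same $\mf k$ and $V$, and the centralizer of $(\varphi_t,N)$ has Lie algebra $\mf t$. So any element which conjugates one such pair to another lies in $\tilde\Gamma$. It follows that $t\mapsto(\varphi_t,N)$ is an open immersion $T_{\rm reg}/\tilde\Gamma\to\Par_G$.

For every $P$, the restriction of $\cS_P$ to this substack is $\Ind_S^{\tilde\Gamma}(\cO(T_{\rm reg})\otimes\rho)$. Its endomorphism algebra is $\cO(T_{\rm reg})\rtimes\C[\Gamma,\natural]$. So restriction gives maps $\Hom(\cS_P,\cS_Q)\to\cA$.

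Take $t\in T_{\rm reg}$ with $\Gamma_t=1$. Then $\cS_{P,t}$ does not depend on $P$. By \eqref{eq:conj}, each $\Hom(\cS_{P,t},\cS_{Q,\gamma t})$ is generated by an isomorphism. That restricts to a nonzero multiple of $[\gamma]$. Hence our maps are generically bijective.
\end{proof}

Thus the $A_{Q,P}=\Hom(\cS_P,\cS_Q)$ form a system of lattices in $\cA$, in the sense of the Appendix. The objects $(P,t)$ considered there are the $\cS_{P,t}$.

Let $\mathbb H$ be the twisted graded Hecke algebra of $(J_u,J_L,N,\rho)$ from \cite[\S1]{AMS2}, with $\mathbf r=1/2$. It is $\cO(\mf t)\otimes\C[\Gamma_u]$ as a vector space. For a simple indivisible root $\beta$, with mirror $\Delta\ni u$, it has the relation
\[
[s_\beta]\,f-(s_\beta f)\,[s_\beta]=\tfrac12c_\Delta\,(f-s_\beta f)/\beta .
\]
We use the following theorem of Lusztig and Solleveld \cite[Theorems A and B]{Sol2}. The completion of $\mathbb H$ at the central character $\Gamma_uy_0$ is isomorphic to the completion of
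\begin{equation}\label{eq:Sol}
\End^*_{D^b_K(V)}\Big(\bigoplus\nolimits_{w\in\Gamma_u/\Gamma_t}\Ind_{w^{-1}\la}C\Big).
\end{equation}
In \cite{Sol2} the group $J_u$ is replaced by the open subgroup generated by $J_u^\circ$ and the normalizer of the cuspidal datum. This does not affect the endomorphism algebra of the $\Eis_{w^{-1}\la}\Phi(C)$. Indeed, the algebra for the smaller group is an $\cO(\mf t)$-module summand of that for the larger one, and the ranks agree by Proposition \ref{prop:Hom}.

\begin{lem}\label{lem:type}
The system $(A_{Q,P})$ satisfies Condition \ref{cond}.
\end{lem}
\begin{proof}
Let $t$ be a general point of a prime divisor $\Theta$. A weight of $T$ can occur in $\mf k\times V$ only if its value at $t$ lies in a fixed finite set. So the nonzero weights which occur are multiples of one primitive character $\alpha$, constant on $\Theta$. Hence $\cS_{P,t}$ depends only on the sign of $\alpha$ on $P$. If there are such weights, then $\Gamma_u$ contains the reflection in $\alpha$, and both signs occur in \eqref{eq:Sol}. By \eqref{eq:conj} and Corollary \ref{cor:Ext}, the algebra $\hat A_t$ of the Appendix is Morita equivalent to the completion of $\mathbb H$.

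The algebra $\mathbb H$ is a filtered deformation of a twisted crossed product of $\cO(\mf t)$ by a finite group. So it has finite global dimension, which gives (a).

Let $\beta$ be an indivisible root of $J_u$, with mirror $\Delta$. Then $t\in\Delta$ if and only if $\beta(y_0)=0$, and $t\in\Delta^+\cup\Delta^-$ if and only if $\beta(y_0)=\pm c_\Delta/2$. This happens for at most one pair $\pm\beta$. By Lusztig's first reduction theorem \cite[\S8]{Lus2}, we can count the simple $\mathbb H$-modules with central character $\Gamma_uy_0$ in rank at most one. There are two if $\Theta$ is a translate, two if $\Gamma_t\ne1$ and $\Theta$ is not a mirror, and one in all other cases. This gives (b). It also gives (c), since there are only two signs.

Suppose that $\Gamma_t\ne1$ and that $\Theta$ is not a mirror. Then $\Theta$ contains $u$, and no multiple of the character defining $\Theta$ occurs in $\Lie J_u$. So $T$ acts trivially on $\mf k\times V$, and $\cS_{P,t}$ does not depend on $P$. Now \eqref{eq:conj} provides the isomorphisms required in (d).
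\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Part (1) is Lemma \ref{lem:proj}. By Lemmas \ref{lem:gen} and \ref{lem:type} and Theorem \ref{thm:order}, there are $g_P\in\C(T)^\times$ such that
\begin{equation}\label{eq:main}
g_Q\Hom(\cS_P,\cS_Q)\,g_P^{-1}=\cH_{Q,P}
\end{equation}
for all $P$ and $Q$. The case $Q=P$ is part (2).
\end{proof}

\section{Relation with Bernstein blocks}\label{sec:blocks}

Let $\sigma$ be a unitary supercuspidal representation of $L$. The torus $T$ is isogenous to the group of unramified characters of $L$, and we write $\sigma_t$ for the twists of $\sigma$. Each $\Pi_P=I_P^G(\sigma\otimes\cO(T))$ is a progenerator of the block of $\fs=[L,\sigma]_G$, and this block has finite global dimension \cite{Ren}.

Let $\Gamma(\sigma)$ be the group of maps $t\mapsto w(t)c$ with $w\in W(G,L)$, $c\in T$ and $w\sigma\cong\sigma_c$. By the geometric lemma, $B_{Q,P}=\Hom_G(\Pi_P,\Pi_Q)$ is a free $\cO(T)$-module of rank $|\Gamma(\sigma)|$. Over $\C(T)$ the standard intertwining operators $J_{Q|P}$ are isomorphisms. Moreover $B_{P,P}$ becomes a crossed product $\cA(\sigma)$ of $\C(T)$ by $\Gamma(\sigma)$; see \cite{Hei,Sol1}. We fix $\C(T)$-linear identifications between the $\Pi_P$. Then the $B_{Q,P}$ form a system of lattices in $\cA(\sigma)$.

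Recall the following facts about $\mu=\prod_\alpha\mu_\alpha$ from \cite[\S5.4]{Sil} and \cite[\S IV--V]{Wal}. The product $J_{P|Q}J_{Q|P}$ is a constant times the product of the $\mu_\alpha^{-1}$, over the walls between $P$ and $Q$. Let $t$ be a general point of a prime divisor. At most one $\mu_\alpha$ has a zero or a pole at $t$.
\begin{itemize}
\item If $\Gamma(\sigma)_t=1$, then $\mu$ has no zero at $t$, and every $J_{Q|P}$ is regular and nonzero at $t$.
\item Suppose that $\Gamma(\sigma)_t$ is generated by the reflection in a root $\alpha$. Then $\mu$ has no pole at $t$. Let $M_\alpha\supset L$ be the Levi subgroup attached to $\alpha$. If $\mu(\sigma_t)=0$, the induction of $\sigma_t$ to $M_\alpha$ is irreducible. Otherwise it is a sum of two inequivalent irreducible representations, and all $J_{Q|P}$ are regular and invertible at $t$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:2}]
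We examine the system $(B_{Q,P})$ at a general point $t$ of a prime divisor. Let $\hat B_t$ be its completion, as in the Appendix.

If $\Gamma(\sigma)_t=1$, then $J_{Q|P}$ generates the morphisms from $(P,t)$ to $(Q,t)$. So these objects are isomorphic unless some $\mu_\alpha$ has a pole at $t$ and the wall of $\alpha$ lies between $P$ and $Q$. Hence $\hat B_t$ has two simple modules if $\mu$ has a pole at $t$, and one otherwise.

If $\Gamma(\sigma)_t\ne1$, the intertwining operators for the walls other than that of $\alpha$ are invertible at $t$. So we may replace $G$ by $M_\alpha$. Then $\hat B_t$ has one simple module if $\mu(\sigma_t)=0$. Otherwise it has two, and the intertwining operators give monomial isomorphisms of every degree.

Assume (i)--(iii). By the Skolem--Noether theorem, (iii) gives an isomorphism $\cA(\sigma)\cong\cA$ which is the identity on $\C(T)$. By (ii) and the above, $(B_{Q,P})$ satisfies Condition \ref{cond}. Theorem \ref{thm:order} and \eqref{eq:main} yield an isomorphism
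\[
\theta\colon\End_G\big(\textstyle\bigoplus_P\Pi_P\big)\longrightarrow\End\big(\bigoplus_P\cS_P\big),
\]
which is the identity on $\prod_P\cO(T)$. The complex $\bigoplus_P\cS_P$ is compact in $\IndCoh(\Par_G)$ and has no other self-extensions. Hence $\pi\mapsto\Hom_G(\bigoplus\Pi_P,\pi)\otimes_\theta\bigoplus\cS_P$ is continuous and fully faithful.

Conversely, such a functor gives an isomorphism $\theta$. Over $\C(T)$ it yields (i) and (iii). It yields (ii) because, on both sides, the two sets of divisors are determined by the groups $\Gamma_t$ and the numbers of simple modules.
\end{proof}

The functor sends a module of finite length to a coherent complex, because the global dimension is finite. It is linear over $\cO(T)^\Gamma$. So an irreducible representation with cuspidal support $\sigma_t$ is sent to a complex supported over $\varphi_t$.

\begin{lem}\label{lem:Levi}
Suppose that every inertial class $\fs$ of $G$ is matched with a class $\fs^\vee$, injectively, such that \textup{(i)--(iii)} hold. Then the conclusions of Theorem \ref{thm:3} hold for $G$.
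\end{lem}
\begin{proof}
Let $\mathrm{LL}_G$ be the sum of the functors from Theorem \ref{thm:2}. It is fully faithful by Theorem \ref{thm:1}(1).

Let $Q$ be a standard parabolic subgroup with Levi factor $M$. The blocks of $M$ above $\fs$ are given by conjugates of $(L,\sigma)$ that lie in $M$. We match them with the corresponding conjugates of $(L,\psi,\rho)$. By (i), this matching is again injective. So let $L\subset M$ and $P\subset Q$, and let $B^M$ and $A^M$ be the endomorphism algebras of $\Pi_{P\cap M}$ and $\cS_{P\cap M}$, formed for $M$. Parabolic induction embeds them in $B_{P,P}$ and $A_{P,P}$. Generically they become the parts $\cA(\sigma)_M$ and $\cA_M$ of the crossed products indexed by the elements of $\Gamma$ that come from $M$.

Since $I_Q^G$ is exact and faithful, $B^M=B_{P,P}\cap\cA(\sigma)_M$. Hence $A^M\subset\theta(B^M)$. Conditions (i)--(iii) are inherited by $M$. By Theorem \ref{thm:order}, the orders $A^M$ and $\theta(B^M)$ are therefore conjugate in $\cA_M$. They are reflexive, have the same discriminant, and one contains the other, so they are equal. We define $\mathrm{LL}_M$ on this block by means of $\theta|_{B^M}$. Both $\mathrm{LL}_G\circ I_Q^G$ and $\Eis_Q\circ\,\mathrm{LL}_M$ then send a $B^M$-module to its tensor product with $\cS_P$ over $B^M$.
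\end{proof}

\section{Inner forms of $\GL_n$ and $\SL_n$}\label{sec:SL}

Let $D$ be a central division algebra of dimension $d^2$ over $F$. Put $n=md$, $G=\GL_m(D)$ and $G^\sharp=\SL_m(D)$. The Hasse invariant of $D$ determines a character $\chi_D$ of $Z(\SL_n(\C))$, of order $d$. Choose $k\in\Z$ with $\chi_D(\zeta)=\zeta^{-k}$, so that $\gcd(k,n)=m$. For $G^\sharp$ we use the isogeny $\SL_n(\C)\to\PGL_n(\C)$, and for $G$ the isogeny $\SL_n(\C)\times\C^\times\to\GL_n(\C)$.

We need the following facts about a supercuspidal representation $\pi$ of $\GL_{m'}(D)$. Put $n'=m'd$ and $k'=kn'/n$. The first two facts come from \cite{DKV,Bad,Tad,Sec}; see also \cite[\S5.1]{AMS2}.
\begin{enumerate}[(A)]
\item The parameter of $\pi$ is $\psi_\pi=\tau\otimes\Sym^{a-1}$, with $\tau$ irreducible and $\gcd(a,m')=1$. So $a$ divides $d$ and is determined by $\dim\tau$. The map $\pi\mapsto\psi_\pi$ is injective and commutes with twists by characters of $F^\times$.
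\item Let $j(\pi,\pi')$ be the product of the two standard intertwining operators for $\pi\times\pi'$. It is a positive constant, unless $\pi'$ is an unramified twist $\pi_z$. In that case it is a positive constant times
\[
\frac{(1-q^{-af}z^f)(1-q^{-af}z^{-f})}{(1-z^f)(1-z^{-f})},
\]
where $f$ is the number of unramified characters which stabilize $\pi$.
\item Let $X(\pi)$ be the group of characters $\gamma$ of $F^\times$ with $\pi\otimes\gamma\cong\pi$. The two central extensions of $X(\pi)$ defined by the lines $\Hom(\pi\otimes\gamma,\pi)$ and by the lines $\Hom(\psi_\pi\otimes\gamma,\psi_\pi)^{\otimes(-k')}$ are isomorphic. This is a reformulation of \cite[Lemma 12.5]{HiSa}, proved in all characteristics in \cite[\S3]{ABPS2}.
\end{enumerate}

Let $L=\prod_i\GL_{m_i}(D)$, and let $\omega=\bigotimes_i\omega_i$ be unitary and supercuspidal, with parameter $\psi=\bigoplus_i\psi_i$. Define $n_i$, $k_i$ and $a_i$ as above. The torus of $L$ is $T=Z(\check L)=\prod_i\C^\times$, and that of $L^\sharp=L\cap G^\sharp$ is $T^\sharp=T/\C^\times$.

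The character $\chi(z)=\prod_iz_i^{k_i}$ of $Z=Z(\check L)\cap\SL_n(\C)$ has finite order. Its restriction to the centre of $\SL_{a_i}(\C)\subset J_L$ is faithful, because $\gcd(k_i,a_i)=1$ by (A). So $\chi$ is a cuspidal enhancement of $\psi$. For the same reason, every irreducible $\rho$ lying over $\chi$ is a cuspidal enhancement of the image $\psi^\sharp$ of $\psi$ in $\PGL_n(\C)$.

\begin{lem}\label{lem:mu}
For these data, condition \textup{(ii)} holds for $G$ and for $G^\sharp$.
\end{lem}
\begin{proof}
By (A), the mirrors in $T$ are the components of the sets on which the twists of $\psi_i$ by $t_i$ and of $\psi_j$ by $t_j$ are isomorphic. For such a mirror $\Delta$ we have $\mf j_\Delta=\Sym^{a_i-1}\otimes\Sym^{a_i-1}$, with weight $t_i/t_j$. So $c_\Delta=2a_i$, and the translates are obtained by multiplying $t_i/t_j$ by $q^{\pm a_i}$. This agrees with (B). The intertwining operators and the root spaces are the same for $G$ and $G^\sharp$, so both sets of divisors descend to $T^\sharp$.
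\end{proof}

Consider the triples $(w,\gamma,c)$, with $w\in W(G,L)$, $\gamma$ a character of $F^\times$ and $c\in T$, such that $w\omega\otimes\gamma\cong\omega_c$. Let $\Xi$ be the quotient of this group by the triples with $w=1$, $c$ scalar and $\gamma$ the corresponding unramified character. It is finite. It acts on $T^\sharp$ by $t\mapsto w(t)c$, with kernel $\Xi_0=\bigcap_iX(\omega_i)$. Define two twisted group algebras of $\Xi$:
\begin{align*}
E&=\bigoplus\nolimits_{(w,\gamma,c)\in\Xi}\ \bigotimes\nolimits_i\Hom\big(\omega_i\otimes\gamma,(\omega_c)_{w(i)}\big),\\
E^\vee&=\bigoplus\nolimits_{(w,\gamma,c)\in\Xi}\ \bigotimes\nolimits_i\Hom\big(\psi_i\otimes\gamma,(\psi_c)_{w(i)}\big)^{\otimes(-k_i)}.
\end{align*}
In both, the product is given by composition and permutation of the factors.

\begin{lem}\label{lem:E}
\begin{enumerate}[\textup{(}a\textup{)}]
\item $E\cong E^\vee$ as $\Xi$-graded algebras.
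\item Over $\C(T^\sharp)$, the endomorphism algebra of $I_{P^\sharp}^{G^\sharp}(\omega|_{L^\sharp}\otimes\cO(T^\sharp))$ is $\C(T^\sharp)\rtimes E$.
\item For $\psi^\sharp$ we have $\End_{\tilde\Gamma}(\Ind_Z^{\tilde\Gamma}\chi)\cong E^\vee$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Consider the groupoid whose objects are the supercuspidal representations $\pi$ of the groups $\GL_{m'}(D)$, one from each class. Its arrows $\pi\to\pi'$ are the characters $\gamma$ with $\pi\otimes\gamma\cong\pi'$. The lines $\Hom(\pi\otimes\gamma,\pi')$ and $\Hom(\psi_\pi\otimes\gamma,\psi_{\pi'})^{\otimes(-k')}$ define two central extensions of this groupoid. By (C) they are isomorphic on automorphism groups, and hence isomorphic. Take tensor products.

(b) We have to normalize the intertwining operators compatibly with twists. By (B), $j(\pi,\pi')=r_0(\pi,\pi')\,r_0(\pi',\pi)$, where $r_0$ is a positive constant, multiplied by $(1-q^{-af}z^f)/(1-z^f)$ if $\pi'=\pi_z$. This $r_0$ is invariant under simultaneous twists of $\pi$ and $\pi'$.

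Let $\pi$ and $\pi'$ have parameters of dimensions $n'$ and $n''$, and let $-1$ act on them by $\epsilon$ and $\epsilon'$. Put $b(\pi,\pi')=1$ if $n'n''$ is even. If $n'n''$ is odd, put $b(\pi,\pi')=\epsilon$ when $\epsilon=\epsilon'$, and $b(\pi,\pi')=\sqrt{-1}\,\epsilon$ when $\epsilon\ne\epsilon'$. Then $r=b\,r_0$ satisfies
\[
r(\pi,\pi')\,r(\pi',\pi)=j(\pi,\pi'),\qquad r(\pi\otimes\gamma,\pi'\otimes\gamma)=\gamma(-1)^{n'n''}r(\pi,\pi').
\]

Represent each permutation $w$ of the blocks by a permutation matrix. Let $R_w\colon I(\omega_t)\to I(w\omega_t)$ be the standard intertwining operator between the representations induced from upper triangular parabolic subgroups, divided by the product of the factors $r$ over the inversions of $w$. The first identity gives $R_{w'w}=R_{w'}R_w$.

Let $M_\gamma\colon I(\omega_t)\to I(\omega_t\otimes\gamma)$ be multiplication of functions by $\gamma\circ\Nrd$. It is $G^\sharp$-equivariant. It commutes with the unnormalized operator for $w$ up to the factor $\gamma(\Nrd w)$, which is the product of the $\gamma(-1)^{n_in_j}$ over the inversions of $w$. By the second identity, $M_\gamma$ commutes with $R_w$.

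For an element $e$ of $E$ of degree $(w,\gamma,c)$, we obtain the $G^\sharp$-map
\[
I(e)\,R_w\,M_\gamma\colon I(\omega_t)\longrightarrow I(\omega_{w(t)c}),
\]
which is rational in $t\in T^\sharp$. These maps multiply as in $E$. The lines $\Hom_L(w\omega\otimes\gamma,\omega_c)$ span $\Hom_{L^\sharp}(w\omega,\omega_c)$ and are independent \cite{HiSa,ABPS1}. So by the geometric lemma our maps give a basis over $\C(T^\sharp)$.

(c) The group $\C^\times\tilde\Gamma\subset\GL_n(\C)$ consists of the block permutation matrices whose blocks are isomorphisms $\psi_i\otimes\gamma\to(\psi_c)_{w(i)}$. By (A) it is an extension of $\Xi$ by $Z(\check L)$. Likewise $\tilde\Gamma$ is an extension of $\Xi$ by $Z$. The endomorphisms of $\Ind_Z^{\tilde\Gamma}\chi$ are spanned by the right multiplications by the $g^{-1}$, with $g\in\tilde\Gamma$. So they form the twisted group algebra of the pushout of this extension by $\chi^{-1}$, which is $E^\vee$.
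\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3} for inner forms of $\GL_n$ and $\SL_n$]
Identify $E$ with $E^\vee$, and let $E_0$ be the part indexed by $\Xi_0$. We have
\[
E_0=\End_{L^\sharp}(\omega)=\End_S(\Ind_Z^S\chi).
\]
A primitive idempotent $e\in E_0$ thus cuts out an irreducible summand $\sigma$ of $\omega|_{L^\sharp}$, and also an irreducible representation $\rho$ of $S$ over $\chi$. We match $\sigma$ with $(\psi^\sharp,\rho)$. By Lemma \ref{lem:E}, both $\cA(\sigma)$ and $\cA$ are equal to $e\,(\C(T^\sharp)\rtimes E)\,e$. This gives (i) and (iii), while (ii) is Lemma \ref{lem:mu}.

Every block of $G^\sharp$ arises in this way, and we use one $\omega$ from each class under conjugation and twisting. For fixed $\omega$, the inertial classes on both sides correspond to the $\Xi$-orbits of simple $E_0$-modules. Different classes of $\omega$ give inertially inequivalent $\psi^\sharp$, by (A). So the matching is injective, and Lemma \ref{lem:Levi} applies.

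For $G$ we match $\omega$ with $(\psi,\chi)$, and repeat the argument with $T$ and the triples $(w,1,c)$. Finally we tensor all sheaves with the character $z^k$ of the factor $\C^\times$ of $\tilde G$. The kernel of $\tilde G\to\GL_n(\C)$ then acts trivially. So the functors for $G$ take values in the usual stack of parameters modulo $\GL_n(\C)$.
\end{proof}

\begin{ex}
We reconsider the example of $\SL_5(D)$ from \cite{ABPS1}, with $D$ a quaternion algebra. Let $\tau$ be a representation of $D^\times$ with an irreducible parameter of $\bW_F$, such that $X(\tau)=\{1,\gamma,\eta,\gamma\eta\}$. Assume that $\gamma$, $\eta$ and $\gamma\eta$ are ramified, which requires residual characteristic $2$. Take $\omega=\tau\otimes1\otimes\gamma\otimes\eta\otimes\gamma\eta$.

There are no mirrors, and $\Gamma=\Xi$ is the Klein four group. The isomorphisms $\psi_\tau\otimes\gamma\to\psi_\tau$ and $\psi_\tau\otimes\eta\to\psi_\tau$ anticommute, and $k_1$ is odd. So $\natural$ is nontrivial, and
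\[
\End(\cS_P)\cong\cO(T^\sharp)\rtimes\C[\Gamma,\natural].
\]
Thus the twisted crossed product found on the $p$-adic side in \cite{ABPS1} is the endomorphism algebra of a coherent complex on the stack of parameters.
\end{ex}

\section{Classical groups}\label{sec:classical}

Let $F$ have characteristic zero, and let $G$ be a symplectic, special orthogonal or unitary group. We take $\tilde G=\check G$. We use the following results \cite[Theorems B and C]{AMS3}. The correspondence of Arthur and M\oe glin for supercuspidal representations induces an injection $\fs\mapsto\fs^\vee$. The block of $\fs$ is the module category of an extended affine Hecke algebra $\cH_\fs$, without a 2-cocycle. This algebra is the endomorphism algebra of a progenerator, and it is isomorphic to the algebra attached to $\fs^\vee$ in \cite{AMS2}, specialized at $q^{1/2}$. On the Bernstein torus $T_\fs$ the isomorphism is given by the supercuspidal correspondence.

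\begin{proof}[Proof of Theorem \ref{thm:3} for classical groups]
We check (i)--(iii) and apply Lemma \ref{lem:Levi}. The isomorphism of algebras identifies the two quotients $T_\fs$ and $T_{\fs^\vee}$ of $T$, and the finite groups $W_\fs$ and $W_{\fs^\vee}$ which act on them. The preimages of these groups are $\Gamma(\sigma)$ and $\Gamma$, so (i) holds.

By its construction in \cite[\S3]{AMS2}, the algebra attached to $\fs^\vee$ localizes to the graded algebras $\mathbb H$ of Section \ref{sec:Hecke}. So the number of irreducible representations with cuspidal support $\sigma_t$ equals the number of simple $\mathbb H$-modules with central character $\Gamma_uy_0$. As in the proof of Theorem \ref{thm:2}, this gives (ii).

For (iii) we show that both Brauer classes are trivial. The algebra $\cA(\sigma)$ is Morita equivalent to the generic fibre $\C(T_\fs)\rtimes W_\fs$ of $\cH_\fs$, which is a matrix algebra.

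On the other side, let $\psi_-$ be the part of $\psi$ on the $T$-fixed subspace of the standard representation. It is discrete, so its centralizer $S_-$ in the full isometry group of that subspace is an elementary abelian 2-group. (In the unitary case we take the centralizer in the general linear group.) The group $\tilde\Gamma$ preserves this subspace, and acts on it through $S_-$. The resulting map $\tilde\Gamma\to S_-$ is injective on $\pi_0(S)$. So $\rho$ is a character, and it extends to $\tilde\Gamma$. Hence $\natural$ is trivial.
\end{proof}

\appendix
\section{Orders in twisted crossed products}

We keep $T$, $\Gamma$, $\cA$, the mirrors and their translates from Section \ref{sec:prelim}. A \emph{system of lattices} is a family of $\cO(T)$-subbimodules $A_{Q,P}\subset\cA$, indexed by pairs of chambers, with $1\in A_{P,P}$ and $A_{Q',Q}A_{Q,P}\subset A_{Q',P}$. Each $A_{Q,P}$ must span $\cA$, and be finitely generated and projective as a right $\cO(T)$-module.

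For $t\in T$ let $\hat A_t$ be the completion of $\bigoplus A_{Q,P}$ over $\cO(T)^\Gamma$ at the image of $t$. It contains an idempotent for every chamber $P$ and every $t'\in\Gamma t$. We denote the associated projective module by $(P,t')$. A morphism $(P,t)\to(Q,\gamma t)$ is \emph{monomial of degree $\gamma$} if it lies in $[\gamma]\Frac\hat\cO_t$.

Let $t$ be a general point of a prime divisor $\Theta$. Then $\Gamma_t$ is trivial, or is generated by a reflection $s$ which fixes $\Theta$ pointwise. It is trivial if $\Theta$ is a translate of a mirror.

\begin{cond}\label{cond}
For every prime divisor $\Theta$ and general $t\in\Theta$:
\begin{enumerate}[(a)]
\item $\hat A_t$ has finite global dimension.
\item If $\Theta$ is a mirror, or if $\Gamma_t=1$ and $\Theta$ is not a translate, then $\hat A_t$ has only one simple module.
\item If $\Theta=\Delta^\pm$, then $(P,t)\cong(Q,\gamma t)$ if and only if $\Delta$ does not separate $P$ and $\gamma^{-1}Q$.
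\item If $\Gamma_t\ne1$ and $\Theta$ is not a mirror, then $\hat A_t$ has two simple modules. Moreover, for all $P$, $Q$ and $\gamma$ there is a monomial isomorphism $(P,t)\to(Q,\gamma t)$ of degree $\gamma$.
\end{enumerate}
\end{cond}

\begin{thm}\label{thm:order}
Suppose that $(A_{Q,P})$ satisfies Condition \ref{cond}. Then involutions $\tilde s_\Delta$ as in Definition \ref{def:H} exist. For every choice of them there are $g_P\in\C(T)^\times$ with $g_QA_{Q,P}\,g_P^{-1}=\cH_{Q,P}$ for all $P$ and $Q$.
\end{thm}
\begin{proof}
We first determine the local structure at a general $t\in\Theta$. Write $\hat\cO=\hat\cO_t$, and let $z$ be a local equation of $\Theta$.

Suppose that $\Gamma_t=1$. Then all $\End(P,t')$ are equal to $\hat\cO$, and all morphisms are monomial. If $\Theta$ is not a translate, all objects are isomorphic by (b). If $\Theta$ is a translate, then by (c) the algebra $\hat A_t$ is Morita equivalent to
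\[
\begin{pmatrix}\hat\cO&\hat\cO\\ u\hat\cO&\hat\cO\end{pmatrix}
\]
for a non-unit $u$. The zeros of $u$ lie in the locus where $\bigoplus A_{Q,P}$ is not an Azumaya algebra. Near a general $t$ this locus is contained in $\Theta$, so $u\hat\cO=z^i\hat\cO$. Localized at $z$, such an order has finite global dimension only if $i\le1$. Hence $i=1$.

Suppose that $\Gamma_t=\{1,s\}$, and choose $z$ with $s(z)=-z$. Then $\End(P,t)$ is an order over $\hat\cO^s$ in $M_2(\Frac\hat\cO^s)$. The crossed product $\hat\cO\rtimes\C[\Gamma_t,\natural]$ is hereditary at $z=0$ and Azumaya elsewhere. So it lies in exactly two larger reflexive orders, namely
\begin{equation}\label{eq:max}
\hat\cO\oplus(1-\tilde s)z^{-1}\hat\cO
\end{equation}
for the two involutions $\tilde s\in\C^\times[s]$. Both are isomorphic to $M_2(\hat\cO^s)$, and conjugation by $z$ interchanges them. If $\Theta$ is not a mirror, (d) shows that $\End(P,t)$ is conjugate under $\Frac(\hat\cO)^\times$ to the crossed product itself, and is spanned by monomials.

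Let $\Theta$ be a mirror. By (b), all objects are multiples of one indecomposable object $I$. The ring $\End(I)$ is local and of finite global dimension. If $(P,t)=I$, then a lattice in the simple module of $M_2(\Frac\hat\cO^s)$ has a finite free resolution over $\End(I)$. That is impossible, since the ranks over $\hat\cO^s$ are $2$ and $4$. So $(P,t)=I\oplus I$ and $\End(I)=\hat\cO^s$. Each $\Hom(I,(Q,t'))$ is free of rank two over $\hat\cO^s$, and therefore free of rank one over $\hat\cO_{t'}$. Semilinear bijections between these modules give monomial isomorphisms of every degree.

Now we globalize. The set $\{f:[\gamma]f\in A_{Q,P}\}$ is an invertible fractional ideal of $\cO(T)$. Let $d(Q,\gamma,P)$ be its divisor. Let $d_0(Q,\gamma,P)$ be the sum of the $\Delta^P$, over the mirrors $\Delta$ which separate $P$ and $\gamma^{-1}Q$. We claim that $\delta=d-d_0$ is a cocycle:
\[
\delta(Q',\gamma'\gamma,P)=\gamma^{-1}\delta(Q',\gamma',Q)+\delta(Q,\gamma,P).
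\]
Along a divisor which is not a translate, the ideals are generated by monomial isomorphisms, so $d$ is additive and $d_0$ vanishes. Along a translate, a product of two generators is again a generator, except when the first and last objects are isomorphic and the middle one is not isomorphic to them. In that case it is $z$ times a generator. By (c), $d_0$ has exactly the same defect. This proves the claim.

The group of divisors on $T$ is a permutation module for $\Gamma$, so its first cohomology vanishes. Hence $\delta$ is a coboundary. All divisors on $T$ are principal. After conjugating by suitable functions $g_P$, we may therefore assume that $d=d_0$.

Along a divisor which is not a mirror, the completed lattices are spanned by monomials, so they now agree with those of $\cH_{Q,P}$. Along a mirror $\Delta$ every $[\gamma]$ is an isomorphism. Thus $\End(P,t)$ contains the crossed product, and it is one of the orders \eqref{eq:max}. The resulting involution $\tilde s_\Delta$ is determined by the residues of $A_{P,P}$ along $\Delta$. As all $[\gamma]$ are isomorphisms there, it is independent of $P$ and equivariant in $\Delta$. For this choice of involutions, $A_{Q,P}$ satisfies the defining conditions of $\cH_{Q,P}$, and the two agree along every prime divisor. Since $A_{Q,P}$ is projective, they are equal.

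Any other choice of involutions differs from this one by signs on a $\Gamma$-stable set of mirrors. Conjugate by a function whose divisor is the sum of those mirrors. This preserves $d$, and it interchanges the two orders \eqref{eq:max} precisely along those mirrors.
\end{proof}

\end{document}
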